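# Toric RSK correspondence and domain walls in the random dimer model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimum weight perfect matchings of a hexagonal torus of side $n$, with independent exponential weights on the edges of one direction. We construct a toric analog of the Robinson–Schensted–Knuth correspondence and use it to compute the joint law of the ground states in all homology classes. Their dependence on the class is governed by a random spanning forest on the Newton polygon. We deduce that, for almost all classes, the domain wall between neighboring ground states has mean length $n^{5/4+o(1)}$. This is the exponent found in simulations of the random dimer model.

**Contents**

Introduction
1. Toric RSK correspondence
2. Spanning forests
3. Harmonic functions on flat networks
4. Bulk behavior of the energy function
5. Odd loops and spinors
6. Length of domain walls

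References

## Introduction

Write independent exponential or geometric random numbers into the squares of a grid, and look for the heaviest families of disjoint up-right paths. Consider three surfaces on which the grid may be drawn.

On a *quadrant*, the Robinson–Schensted–Knuth (RSK) correspondence turns the optimal weights into the Schur process. On a *cylinder*, the skew correspondence of [SS] leads to the periodic Schur process and the random cylindric partitions of [Bo], and the optimal weights were found in [IMS]. On a *torus*, the paths close up, and there is one optimal family in each homology class. This paper is about the torus.

Disjoint paths encode perfect matchings of the hexagonal lattice. At a positive density of paths, the optimal families are therefore ground states of a dimer model with random weights, a standard model of a two-dimensional glass. The solutions just mentioned give the *energies* of these ground states. The main predictions about the model concern their *geometry*.

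One such prediction is about domain walls. If the boundary conditions are shifted by one step, the ground state changes along a single curve, and this curve appears to have dimension $5/4$. For the related disordered solid-on-solid model, the mean length of the wall was measured in [SKSR] to grow with exponent $1.25\pm0.01$; see also [Mi]. For excitations of the random dimer model on the hexagonal lattice, [CFG] found the dimension $1.250(2)$ and noted that it agrees with that of the loop-erased random walk. To our knowledge, the exponent has not been proved for any dimer model with independent weights. We prove it for the model above, and we explain where the loop-erased walk comes from.

We now state the results.

Let $N=n^2+n+1$ and $\mathbf 1=(1,1,1)$, and set
$$\Lambda=\{f\in\mathbb Z^3: f_1+nf_2+n^2f_3\equiv0 \bmod N\}.$$
The group $\mathbb Z^3/\mathbb Z\mathbf 1$, with $f$ joined to $f+e_1,f+e_2,f+e_3$, is the triangular lattice. Its quotient $\mathbb Z^3/\Lambda$ is an equilateral torus of side $\sqrt N\sim n$. The dual hexagonal graph has $N$ white vertices, $N$ black vertices, and $N$ edges of each of the types $1,2,3$. The type 3 edge crossing the segment $[f+e_1+e_2,f+\mathbf 1]$ receives the weight $\omega(f)$. The $\omega(f)$ are independent exponential variables of mean one, and all other edges have weight zero.

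The *energy* $H(M)$ of a perfect matching $M$ is its total weight. Its *slope* is $(b_1,b_2,b_3)$, where $b_i$ is the fraction of its edges that have type $i$. Slopes lie in the equilateral lattice $\{b\in\Lambda^*:\sum b_i=1\}$, which we identify with $\mathbb Z^2$ using two shortest vectors. They are then the lattice points of a triangle $P$ of area $N/2$, with corners $p_1,p_2,p_3$ and barycentric coordinates $b_i$. Write $\mathcal V=P\cap\mathbb Z^2$. Since $1,n,n^2$ are invertible modulo $N$, the set $V=\mathcal V\setminus\{p_1,p_2,p_3\}$ lies in the interior of $P$. It has $g=(N-1)/2$ points.

Let $M_v$ be the matching of least energy with slope $v$, and let $E(v)=H(M_v)$. This ground state is almost surely unique. If $a\in\mathbb Z^2$ is primitive, then $M_v\triangle M_{v+a}$ is a single loop around the torus, because a family of its components with zero total homology could be exchanged between the two matchings. This loop is the *domain wall*.

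**Theorem A.** *Fix a primitive vector $a\in\mathbb Z^2$ and $\epsilon>0$. As $n\to\infty$, all but $o(N)$ of the slopes $v$ satisfy*
$$n^{5/4-\epsilon}\le \mathbb E\,|M_v\triangle M_{v+a}|\le n^{5/4+\epsilon}.$$

The proof rests on an exact solution of the model. The *cell* of a slope $v$ is the set of external fields in which $v$ is optimal:
$$C_v=\{x\in\mathbb R^2: E(v)-\langle x,v\rangle\le E(u)-\langle x,u\rangle\text{ for all }u\in\mathcal V\}.$$
For $v\in V$ it is a polygon, and we denote its area by $A_v$.

**Theorem B.** *There is an explicit bijection, modulo null sets, between arrays $\omega\in\mathbb R^N$ and pairs $(E,t)$, where $E$ is a convex function on $\mathcal V$ with $E(p_1)=E(p_2)=0$ and $t\in(\mathbb R/\mathbb Z)^V$. The function $E$ is the ground state energy of $\omega$, and*
$$d\omega=dE(p_3)\prod_{v\in V}dA_v\,dt_v .$$

If $u-v$ is primitive and $u,v$ are not both corners, set
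$$c_{uv}=\frac{\operatorname{length}(C_u\cap C_v)}{|u-v|}.$$
Set $c_{uv}=0$ otherwise. These conductances make $\mathcal V$ a planar network. Let $\mathbf P$ be the law of its random spanning forest with three trees rooted at $p_1,p_2,p_3$, where a forest has probability proportional to the product of its conductances.

**Theorem C.** *Fix a white vertex of the torus. Let $S_i$ be the set of slopes $v$ for which $M_v$ covers this vertex by an edge of type $i$. Conditionally on $E$, the partition $\mathcal V=S_1\sqcup S_2\sqcup S_3$ has the law of the partition into trees under $\mathbf P$. In particular,*
$$\mathbb E\bigl[\,|M_u\triangle M_v|\bigm|E\,\bigr]=2N\,\mathbf P(u\not\leftrightarrow v),$$
*where $u\not\leftrightarrow v$ means that $u$ and $v$ lie in different trees.*

Interfaces between trees are loop-erased walks on the dual network. So the walk lives in the *space of slopes*. There it separates two given neighbors with probability $n^{-3/4+o(1)}$, and $5/4=2-3/4$. The network is random, dependent, and not uniformly elliptic, so this estimate has to be proved. In §4 we show that $E$ is close to a quadratic function on all scales around a typical slope. In §§5–6 we show that this property forces the exponent $3/4$.

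Several ingredients come from earlier work. The map of Theorem B is a zero temperature form of the spectral transform of [KO]. Formula (1.3) is a form of the tropical limit of Fock's inverse formula [Foc]; for that limit see [Ge], and also [II] and [BB]. The symplectic form in §1 is that of [GK]. The link between tropical Jacobians and spanning trees goes back to [ABKS] and the work cited there. Section 3 uses the length–area method, as in [Sk] and [GJN], and §4 uses Caffarelli's iteration [Ca]. The exponent $3/4$ on $\mathbb Z^2$ is due to Kenyon [Ke], and our treatment follows the strategy of [La] and [BLV]. A solvable disordered dimer model at positive temperature was introduced in [DV].

Two groups of questions remain open. First, we determine the mean length of the wall, but not its distribution or its scaling limit, and we do not remove the exceptional slopes. Second, the method needs exponential weights on one type of edge. The simulations in [CFG] have weights on all edges, and universality is not proved here.

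Constants $c,C>0$ without subscripts may change from line to line.

## 1. Toric RSK correspondence

A function on $\mathcal V$ is *convex* if it agrees with its convex envelope on $P$, which we denote by the same letter. Let $\mathcal C$ be the cone of convex $E$ with $E(p_1)=E(p_2)=0$. Its interior consists of the *strictly convex* functions, those with all $A_v>0$. We call $E$ *generic* if its domains of linearity are triangles of area $\frac12$.

On the closure of the set of generic functions with a given triangulation, $c_{uv}$ is linear in $E$ if $uv$ is an edge, and is zero otherwise. Hence $c_{uv}$ is continuous and piecewise linear on $\mathcal C$. Set
$$\Delta\varphi(v)=\sum_u c_{uv}(\varphi(v)-\varphi(u)),\qquad Q(\varphi)=\sum_e c_e(\nabla_e\varphi)^2 .$$
The boundary of $C_v$ closes up, so *affine functions are harmonic on $V$*. For strictly convex $E$, moving the sides of $C_v$ and then using homogeneity gives
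$$dA_v=-\Delta(dE)(v),\qquad \Delta E(v)=-2A_v,\qquad v\in V.\tag{1.1}$$
In determinants and inverses, $\Delta$ has zero boundary conditions at the corners.

Take $E\in\mathcal C$ and $t\in\mathbb R^V$, and extend $t$ by zero to the corners. For $f\in\mathbb Z^3$ define
$$U(f)=\min\bigl\{\tfrac12Q(m-t):\ m\in\mathbb Z^{\mathcal V},\ m(p_i)=f_i\bigr\}.\tag{1.2}$$
Let $v_*$ be the unique slope with $b_3(v_*)=1/N$. Define $\omega=\Phi(E,t)$ by
$$\omega(f)=U(f+e_1)+U(f+e_2)-U(f)-U(f+e_1+e_2)+E(v_*).\tag{1.3}$$
This depends only on $t$ modulo $\mathbb Z^V$. For $\lambda\in\Lambda$, the function $\ell_\lambda=\sum\lambda_ib_i$ is integer valued and harmonic. Adding it to $m$ changes $Q(m-t)$ by an affine function of $f$. Hence $\omega$ is $\Lambda$-periodic.

Now let $E$ be generic. For almost every $t$ the minimizers $m_f$ in (1.2) are unique. They satisfy $m_{f+\lambda}=m_f+\ell_\lambda$, and in particular $m_{f+\mathbf 1}=m_f+1$. They increase with $f$, because $Q$ is submodular. Therefore, for fixed $v$, each triangle of the lattice has exactly one side $[f,f+e_i]$ with $m_{f+e_i}(v)-m_f(v)=1$. The edges crossing these sides form a perfect matching $\widetilde M_v$ of the torus, of slope $v$.

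**Proposition 1.1.** *For the weights (1.3), the matching $\widetilde M_v$ has the least energy among matchings of slope $v$, and this energy is $E(v)$.*

*Proof. Step 1: flows.* Let $\Gamma$ be the graph whose vertices are the triangles of $E$, with two triangles adjacent when they share a side. Identify each triangle with the gradient of $E$ on it. The two triangles along $uv$ then differ by $c_{uv}$ times the vector $u-v$ turned through a right angle. Let $\alpha_i$ be the triangle on the side of $P$ opposite to $p_i$.

The increments of a function on $\mathcal V$ define a flow on $\Gamma$. Choose the orientation so that a function with corner values $f$ gives a flow with divergence (net outflow)
$$d(f)=(f_2-f_3)\alpha_1+(f_3-f_1)\alpha_2+(f_1-f_2)\alpha_3 .$$
Here we use formal sums of vertices of $\Gamma$. For any such integer sum $\mathsf D$ of degree zero, let $U(\mathsf D)$ be the minimum of the cost $\frac12\sum c_e(F_e-\nabla_et)^2$ over integer flows $F$ with divergence $\mathsf D$. Then $U(d(f))=U(f)$.

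Label the white and black vertices of the hexagonal lattice by the integer combinations $\mathsf w$ and $\mathsf b$ of $\alpha_1,\alpha_2,\alpha_3$ of degrees $-1$ and $1$. The faces around them are $\mathsf w+\alpha_i$ and $\mathsf b-\alpha_i$. An edge of type $k$ joins $\mathsf w$ to $\mathsf b=\mathsf w+\alpha_i+\alpha_j$, where $\{i,j,k\}=\{1,2,3\}$. For a vertex $y$ of $\Gamma$, give this edge the weight
$$r_y(\mathsf{wb})=U(\mathsf w+y)+U(\mathsf b-y)-U(\mathsf w+\alpha_i)-U(\mathsf w+\alpha_j).$$
The weight $r_{\alpha_3}$ vanishes on types 1 and 2, and equals $\omega-E(v_*)$ on type 3.

*Step 2: dependence on $y$.* We claim that $r_y$ is periodic, and that for matchings $M$ of the torus
$$\sum_{e\in M}r_y(e)=H(M)-\langle y,\operatorname{slope}(M)\rangle+\text{const}(y).\tag{1.4}$$
Since $\ell_\lambda$ is harmonic, $c_e\nabla_e\ell_\lambda$ is the drop of a potential $\pi_\lambda$ along the edges of $\Gamma$. Adding the flow $\nabla\ell_\lambda$ gives
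$$U(\mathsf D+d(\lambda))=U(\mathsf D)+\sum_y\mathsf D(y)\pi_\lambda(y)+\tfrac12Q(\ell_\lambda).$$
This proves periodicity. It also shows that $r_y-r_{\alpha_3}=\psi(\mathsf w)+\psi(\mathsf b)$, where translation by $\lambda$ adds $\pi_\lambda(y)-\pi_\lambda(\alpha_3)$ to $\psi(\mathsf w)$ and subtracts it from $\psi(\mathsf b)$. So the sum of $r_y-r_{\alpha_3}$ over $M$ is an affine function of the slope.

Telescope along the cycle formed by the edges of types 1 and 2. This shows that the value of the affine function at $p_2$ minus its value at $p_1$ is $\pi_\lambda(y)-\pi_\lambda(\alpha_3)$, with $\lambda=Ne_3$. For this $\lambda$ we have $\ell_\lambda(u)=|\det(u-p_1,p_2-p_1)|$, so $\pi_\lambda(y)=\pm\langle y,p_2-p_1\rangle$ up to a constant. The flow goes from $\alpha_2\in C_{p_1}$ to $\alpha_1\in C_{p_2}$, so the sign is minus.

The other pairs of corners are treated in the same way. Hence the affine function has gradient $\alpha_3-y$. Finally, $\langle\alpha_3,v\rangle=Nb_3(v)E(v_*)+\text{const}$, and (1.4) follows.

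*Step 3: optimality.* Let $v$ be a vertex of the triangle $y$. We show that at each $\mathsf w$ the matching $\widetilde M_v$ uses an edge with the smallest $r_y$. Up to a term independent of $k$, the weight of the edge of type $k$ at $\mathsf w$ is
$$\rho_k=U(\mathsf w+\alpha_i+\alpha_j-y)+U(\mathsf w+\alpha_k).$$
Let $F_k$ be the optimal flow for $\mathsf w+\alpha_k$. Let $S_1$ be the set of $u$ for which $\widetilde M_u$ uses type 1 at $\mathsf w$. Then $F_3-F_2=\nabla 1_{S_1}$.

By symmetry it suffices to rule out that $v\in S_1$, $\rho_2\le\rho_3$ and $\rho_2<\rho_1$. Let $F$ be optimal for $\mathsf w+\alpha_1+\alpha_3-y$. Decompose $F-F_2$, without cancellation, into cycles and two paths from $\{\alpha_1,\alpha_3\}$ to $\{\alpha_2,y\}$. By convexity, moving one of the paths from $F$ to $F_2$ does not increase the total cost.

A path from $\alpha_1$ to $\alpha_2$ would give $\rho_1\le\rho_2$. So the paths go from $\alpha_1$ to $y$ and from $\alpha_3$ to $\alpha_2$. They share no vertex, since otherwise their tails could be exchanged. Moving the second path produces a competitor for $\rho_3$ of cost at most $\rho_2\le\rho_3$. By uniqueness, this path is $F_3-F_2$.

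Consequently, no triangle on the first path has vertices both in and outside $S_1$. The first of these triangles contains $p_2\notin S_1$, and the last contains $v\in S_1$. This is a contradiction.

By (1.4), the matching $\widetilde M_v$ minimizes $H-\langle y,\text{slope}\rangle$ for each of the three vertices $v$ of $y$. The function $E(v)-\langle y,v\rangle$ also takes equal values at these vertices. So $H(\widetilde M_v)-E(v)$ is constant on $\mathcal V$, and it vanishes at $p_1$. ∎

*Proof of Theorem B.* By Proposition 1.1, $\sum\omega(f)=E(p_3)$. Fix this number $s$.

*Jacobian.* Let $T_i$ be the shift by $e_i$. The function $h_v(f)=m_f(v)-\sum b_i(v)f_i$ is defined on $\mathbb Z^3/\Lambda$. Near a generic point the minimizers are constant. With $\tau=\Delta t|_V$, formula (1.3) there reads
$$\omega=\sum_{v\in V}\tau_v\,(T_1-1)(T_2-1)h_v+(\text{a linear function of }E).$$
The indicator of the type 3 edges of $\widetilde M_v$ is $b_3(v)+(1-T_1T_2)h_v$. Hence
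$$dE(v)=\langle(1-T_1T_2)h_v,\,d\omega\rangle.$$

On functions with zero sum, put $\Pi=(T_1-1)(T_2-1)(1-T_1T_2)^{-1}$. Its eigenvalues are $(\zeta-1)(\zeta^n-1)/(1-\zeta^{n+1})$ with $\zeta^N=1$, $\zeta\ne1$. They are purely imaginary, and $|\det\Pi|=N$. So $\Theta=\langle\Pi^{-1}\cdot,\cdot\rangle$ is a symplectic form.

The two displayed formulas show that $\Phi^*\Theta$ equals $\sum d\tau_v\wedge dE(v)$ plus multiples of $dE(u)\wedge dE(v)$. Take the $g$-th exterior power. Then $N^{-1/2}$ times the Euclidean volume on the hyperplane $\sum\omega=s$ pulls back to
$$d\tau\,dE=\det\Delta\ dt\,dE=dt\,dA,$$
with a constant sign. This is the Jacobian in the theorem.

*Injectivity.* Suppose two generic pairs give the same $\omega$, and that $\omega$ has unique ground states. They have the same $E$ and the same matchings. After an integer shift of $t$ they have the same minimizers $m_f$. The vectors $(T_1-1)(T_2-1)h_v$ are linearly independent, because the Jacobian is nonzero. So the two pairs have the same $\tau$.

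*Surjectivity.* In (1.2) we may assume $\min f_i-N\le m-t\le\max f_i+N$. Otherwise the values of $m-t$ have a gap longer than 1 beyond the corner values, and shortening this gap by 1 does not increase $Q$. Hence $\Phi$ is locally Lipschitz up to the boundary of $\mathcal C$. It is proper, because $E$ is a continuous function of $\omega$.

On the boundary of $\mathcal C$ some cell $C_v$ is a point or a segment. If it is a point, all conductances at $v$ vanish, and $U$ is invariant under $t_v\mapsto-t_v$. If it is a segment, $v$ has exactly two neighbors $v\pm u$, with equal conductances, and $U$ is invariant under $t_v\mapsto t_{v+u}+t_{v-u}-t_v$.

So each polyhedral piece of the boundary of the domain carries an involution that reverses orientation and preserves $\Phi$. By Stokes' theorem, $\int\Phi^*d\xi=0$ for every compactly supported $(2g-1)$-form $\xi$ on the hyperplane. Since the Jacobian has a constant sign, the number of preimages is almost everywhere constant. It therefore equals one. ∎

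A matching of slope $v_*$ has exactly one edge of type 3, and this edge is arbitrary. Thus $E(v_*)=\min_f\omega(f)$.

Also, $\sum A_v\delta_v$ is the Monge–Ampère measure of $E$. By Alexandrov's solution of the Dirichlet problem [Fi, Ch. 2] and (1.1), the map $E\mapsto(E(p_3),A)$ is a diffeomorphism from the interior of $\mathcal C$ onto $\mathbb R\times(0,\infty)^V$. We obtain the following.

**Corollary 1.2.** *For exponential weights, $t$ is uniform and independent of $E$. In the coordinates $s=E(p_3)$ and $A$, the law of $E$ is*
$$e^{-s}\,1\{E(v_*)\ge0\}\,ds\,dA.$$
*For fixed $s>0$, the set $\{A:E(v_*)\ge0\}$ has volume $s^{N-1}/(N-1)!$, and $0\le E\le s$ on it.*

## 2. Spanning forests

*Proof of Theorem C.* By translation invariance we may take the white vertex to be the triangle $\{0,e_1,e_1+e_2\}$. Choose $t$ in the fundamental domain $\{m_0=0\}$. The partition is $(S_1,S_2,S_3)$ exactly when $m_{e_1}=1_{S_1}$ and $m_{e_1+e_2}=1_{S_1\cup S_2}$.

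We use a sufficient condition for optimality in (1.2). Suppose that
$$\Delta(m-t)(u)=\sum_vc_{uv}\,\sigma(u,v),\qquad u\in V,\tag{2.1}$$
with $\sigma$ antisymmetric and $|\sigma|\le\frac12$. Then $m$ is a minimizer. Indeed, for an integer function $k$ vanishing at the corners,
$$\tfrac12Q(m+k-t)-\tfrac12Q(m-t)\ge\tfrac12\sum_ec_e\bigl((\nabla_ek)^2-|\nabla_ek|\bigr)\ge0.$$

Fix a partition with $p_i\in S_i$. Put $\sigma(u,v)=-\frac12$ when $u\in S_i$, $v\in S_j$ and $i<j$. Let $\sigma$ range over $[-\frac12,\frac12]$ on the edges inside the blocks. Define $t$ by (2.1) with $m=0$.

Replacing $m$ by $1_{S_1}$ or by $1_{S_1\cup S_2}$ only changes some values of $\sigma$ from $-\frac12$ to $\frac12$. So all three functions are minimizers, and $t$ produces the given partition.

The resulting vectors $\Delta t$ fill a zonotope. Its volume is the sum of $\prod c_e$ over the forests rooted at the corners that use only edges inside the blocks. These are the forests whose trees span $S_1,S_2,S_3$. Dividing by $\det\Delta$ and using the matrix-tree theorem, we see that the partition has probability at least its $\mathbf P$-probability. Both sides sum to one, so they are equal.

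Finally, $|M_u\triangle M_v|$ is twice the number of white vertices at which the two matchings differ. ∎

## 3. Harmonic functions on flat networks

Fix a positive definite quadratic form $q$. A linear change of variables of determinant one preserves the conductances, and multiplying $E$ by a constant multiplies them all by that constant. We may therefore take $q(x)=\frac12|x|^2$. The lattice and all constants then depend on $q$. We write $B_r(v)$ both for a disc and for the set of vertices in it.

Call $E$ *$\epsilon$-flat* on $B_r(v)\subset P$ if $|E-q-\ell|\le\epsilon r^2$ there for some affine function $\ell$.

Several proofs below go by compactness. Take a sequence of strictly convex functions that are $\epsilon_k$-flat on discs of radii $r_k$, with $\epsilon_k\to0$ and $r_k\to\infty$. Subtract the affine parts and rescale the discs to a fixed one. We call this a *flat sequence*. The rescaled functions converge to $q$, and so do their gradients. On compact subsets of the open disc this has three consequences.

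First, the edges shrink to points, and each cell $C_u$ lies within $o(1)$ of $u$.

Second, the distributional Laplacian of $E$ gives mass $c_e|e|^2$ to the edge $e$. Hence
$$\sum_ec_e|e|^2\delta_e\to2\,dx.\tag{3.1}$$

Third, for a function $\varphi$ on vertices, let $\hat\varphi$ equal $\varphi(u)$ on $C_u$. The side $e^*$ dual to $e$ has length $c_e|e|$. So the distributional gradient of $\hat\varphi$ gives mass $c_e(\nabla_e\varphi)\,e$ to $e^*$. By (3.1), its total variation is locally at most $C\,Q(\varphi)^{1/2}$. If the $\varphi_k$ have locally bounded energy and converge locally uniformly to $\varphi$, then
$$\sum_ec_e(\nabla_e\varphi_k)\,e\,\delta_e\to D\varphi\quad\text{weakly.}\tag{3.2}$$

**Lemma 3.1.** *Along a flat sequence the following hold.*

*(a) If the $h_k$ are positive and harmonic on an open set, then the $\log h_k$ are asymptotically equicontinuous on its compact subsets.*

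*(b) Uniformly bounded harmonic functions have a subsequence that converges locally uniformly to a harmonic function, and (3.2) holds for it.*

*(c) Let the $h_k$ be uniformly bounded near $z$, zero on sets $Z_k$, and harmonic elsewhere. Suppose $Z_k$ contains a connected set of diameter at least $c$ whose distance to $z$ tends to zero. Then $\limsup_k\max_{B_\delta(z)}|h_k|\to0$ as $\delta\to0$.*

*Proof.* If $h\Delta h=0$ on the support of $\chi$, then
$$Q(\chi h)=\sum_{uw}c_{uw}\,h(u)h(w)\,(\chi(u)-\chi(w))^2 .$$
With a smooth cutoff $\chi$, this and (3.1) bound the local energy of $h_k$ in (b) and (c). In case (a), apply the identity to $\chi/h$ and use $(x-y)^2/xy\ge\log^2(x/y)$. This bounds the local energy of $\log h_k$.

Let $\varphi$ be $h_k$ or $\log h_k$. The vertices whose cells meet the circle of radius $\rho$ about $z$ form a connected set. The oscillation $o(\rho)$ of $\varphi$ on this set is at most the sum of $|\nabla_e\varphi|$ over the sides $e^*$ that meet the circle. By the Cauchy–Schwarz inequality and (3.1), for large $k$,
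$$\int_\delta^{\sqrt\delta}o(\rho)\frac{d\rho}\rho\le C\sum_{\delta/2<|e-z|<2\sqrt\delta}\frac{c_e|e|\,|\nabla_e\varphi|}{|e-z|}\le C\sqrt{\log(1/\delta)},$$
where $|e-z|$ is the distance from $e$ to $z$. So $o(\rho)\le C/\sqrt{\log(1/\delta)}$ for some $\rho\ge\delta$. The maximum principle now gives (a), (c), and equicontinuity in (b).

Finally, $\sum c_e\nabla_eh_k\nabla_e\chi=0$ for smooth test functions $\chi$. By (3.2), the limit in (b) is harmonic. ∎

**Corollary 3.2.** *There are $\epsilon_0,\nu,C>0$ with the following properties. If $r\ge1/\epsilon_0$ and $E$ is $\epsilon_0$-flat on $B_r$, then nonnegative harmonic functions on $B_r$ satisfy $\max h\le C\min h$ on $B_{3r/4}$. If $E$ is $\epsilon_0$-flat on all concentric discs with radii between $r$ and $r_0\ge 2r$, then nonnegative harmonic functions on $B_{r_0}$ satisfy*
$$\max_{B_r}h\le\bigl(1+C(r/r_0)^\nu\bigr)\min_{B_r}h .$$

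*Proof.* The Harnack inequality follows from (a) by contradiction. Iterating it gives the second claim. ∎

**Remark 3.3.** Both statements survive the deletion of edges inside a disc whose relative size tends to zero. The circles in the proof avoid this disc, and an isolated singularity of a bounded harmonic function is removable.

## 4. Bulk behavior of the energy function

From now on the weights are exponential. Place the origin at $p_1$.

**Theorem 4.1.** *Every sequence $n\to\infty$ has a subsequence along which $P/n$ converges to a triangle and the following holds for almost every point $z$ of this triangle. There is a positive definite form $q$ such that for each $\epsilon>0$ there are $\rho,c,C>0$ with*
$$\mathbb P\bigl(E\text{ is $\epsilon$-flat on }B_r(v)\text{ for all }r\in[R,\rho n]\bigr)\ge1-Ce^{-cR^{1/5}}$$
*for all large $n$, all $v\in B_{\rho n}(nz)$, and all $R\le\rho n$.*

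We need three lemmas. Write $A(W)=\sum_{v\in W}A_v$.

**Lemma 4.2.** *For each $\kappa>0$ there is $\delta>0$ such that, with probability tending to one, $A(W)\ge\delta N$ for all $W\subset V$ with $|W|\ge\kappa N$.*

*Proof.* We may condition on $s\in[N/2,2N]$. By Corollary 1.2, $A$ is then uniform on a set of volume at least one.

Let $d_v=\min_ib_i(v)$ and $A'_v=d_v^3A_v$. Since $0\le E\le2N$, all cells with $d_v\ge d$ lie in a disc of radius $Cn/d$. Summing over dyadic $d$ gives $A'(V)\le CN$. Each $Nb_i$ takes distinct positive integer values on $V$, so $\prod d_v^{-1}\le C^N$.

The set $\{A'(V)\le CN,\ A'(W)\le\delta N\}$ has $dA'$-volume at most
$$\frac{(\delta N)^{|W|}}{|W|!}\cdot\frac{(CN)^{g-|W|}}{(g-|W|)!}\le\delta^{\kappa N}e^{(C+1)N}.$$
Sum over the at most $2^N$ sets $W$, and take $\delta$ small. ∎

Let $G_*=\Delta^{-1}\delta_{v_*}$. This function is nonnegative, and it is harmonic on $V\setminus\{v_*\}$. By (1.1),
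$$\partial E(v_*)/\partial A_v=-G_*(v).$$
So where $G_*$ is nearly constant, the constraint $E(v_*)\ge0$ treats all cells nearly alike. The next lemma makes this precise.

**Lemma 4.3.** *Let $W,W'\subset V$ be disjoint sets of equal size, and let $0<\delta\le1$. Let $\mathcal G$ be a set of functions with $E(p_3)\le2N$. Suppose that $\max G_*\le e^\delta\min G_*$ on $W\cup W'$ for every strictly convex function within uniform distance 1 of $\mathcal G$. Then*
$$\mathbb P\bigl(A(W)\ge e^{5\delta}A(W')\bigr)\le e^{-\delta^2|W|}+3N\,\mathbb P(E\notin\mathcal G).$$

*Proof.* For $\theta\in[0,\delta]$, multiply the areas in $W$ by $e^{-\theta}$ and those in $W'$ by $e^{(1+\delta)\theta}$. Keep $s$ and the other areas fixed. This map has Jacobian $e^{\theta\delta|W|}$.

Start from the event in question. Along the resulting path $E^\theta$ we have $A(W)\ge e^{2\delta}A(W')$. So while the path is within distance 1 of $\mathcal G$,
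$$\frac d{d\theta}E^\theta(v_*)=\sum_WG_*A-(1+\delta)\sum_{W'}G_*A\ge0.$$
While $E^\theta(v_*)\ge0$, formula (1.1) gives $|dE^\theta/d\theta|\le2\Delta^{-1}A=sb_3-E^\theta\le s$.

Inspect the path at the times $j\delta/2N$, for $0\le j\le2N$. Up to the first of these times at which $E^\theta\notin\mathcal G$, the path stays in the support of the law. The maps expand volume, so each time is the first such time with probability at most $\mathbb P(E\notin\mathcal G)$. If there is no such time, then $E^\delta$ lies in the support. That case has probability at most $e^{-\delta^2|W|}$. ∎

**Lemma 4.4.** *There are $\theta,\epsilon_*\in(0,\frac14)$ and $C$ with the following property. Let $\epsilon,\eta\le\epsilon_*$. Let $u$ be convex on $B_1$, with $|u-q_0|\le\epsilon$ for a quadratic polynomial $q_0$ satisfying $\frac12\le D^2q_0\le2$. Tile the plane by translates of a parallelogram of diameter at most $\eta^3$. Suppose that the Monge–Ampère masses of the tiles in $B_1$ agree up to a factor $1+\eta$. Then some quadratic polynomial $q_1$ satisfies*
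$$|D^2q_1-D^2q_0|\le C(\epsilon+\eta),\qquad |u-q_1|\le\theta^2(\epsilon/2+C\eta)\ \text{ on }B_\theta .$$

*Proof.* We use the Dirichlet problem, the comparison principle, and two-dimensional interior regularity for the Monge–Ampère equation; see [Fi]. Let $\mu$ be the Monge–Ampère measure of $u$. Let $\varkappa$ be its smallest average density on a tile. Since $u$ is close to $q_0$, we have $c\le\varkappa\le C$.

Let $w_b$ solve $\det D^2w_b=b$ in $B_{1/2}$, with $w_b=u$ on the boundary. For $b$ near $\varkappa$ we have $w_b\ge u+C(|x|^2-\frac14)$, so $w_b$ is uniformly Lipschitz. Also $|w_b-w_\varkappa|\le C|b-\varkappa|$.

We claim that $u\le w_b+\eta$ for $b=(1-\eta)\varkappa$. Suppose not. Then each set $O_\lambda=\{u-w_b>\lambda\}$ with $0<\lambda\le\eta/2$ contains a disc of radius $c\eta$. Tiles that meet $O_{\lambda+C\eta^3}$ lie in $O_\lambda$. Comparing the gradient images of $O_\lambda$ under $u$ and $w_b$ gives
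$$\varkappa\,|O_{\lambda+C\eta^3}|\le\mu(O_\lambda)\le(1-\eta)\varkappa\,|O_\lambda|.$$
After $c\eta^{-2}$ iterations we get $c\eta^2\le e^{-c/\eta}$, which is false for small $\eta$.

The same argument gives $u\ge w_b-\eta$ for $b=(1+3\eta)\varkappa$. Hence $|u-w_\varkappa|\le C\eta$.

The function $w_\varkappa$ is uniformly smooth on $B_{1/3}$. There $w_\varkappa-q_0$ solves a linear uniformly elliptic equation with smooth coefficients and right side $\varkappa-\det D^2q_0$. By the maximum principle this constant is $O(\epsilon+\eta)$. So $\|w_\varkappa-q_0\|_{C^3(B_{1/4})}\le C(\epsilon+\eta)$. Take for $q_1$ the Taylor polynomial of $w_\varkappa$ at the origin, and take $\theta$ small. ∎

*Proof of Theorem 4.1. Step 1: the largest scale.* The convex functions $n^{-2}\,\mathbb EE(nx)$ are uniformly bounded. Along a subsequence they converge locally uniformly to a convex function $\sigma$.

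Each value of $E$ is a minimum of linear forms in $\omega$ with coefficients in $[0,1]$, so it is $\sqrt N$-Lipschitz. The exponential measure satisfies a Poincaré inequality, and hence exponential concentration [Le]. Therefore, on a compact subset of the open triangle, $n^{-2}E(nx)$ is within any fixed distance of $\sigma$ with probability at least $1-Ce^{-cn}$.

By Alexandrov's theorem, $\sigma$ is twice differentiable almost everywhere. The absolutely continuous part of its Monge–Ampère measure has density $\det D^2\sigma$; see [Mc]. If this density vanished on a set of positive area, some compact set of positive area would have zero mass. Monge–Ampère measures converge weakly, so small closed neighborhoods of that set would contradict Lemma 4.2.

So at almost every $z$ the second order Taylor term $q$ of $\sigma$ is positive definite. Fix such a $z$, and assume $\epsilon\le\epsilon_0/2$. Let $\epsilon_1$ and $\lambda$ be small constants, to be chosen. For small $\rho$, put $r_0=\rho n$ and
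$$\mathcal F=\{s\le2N,\ E\text{ is $\epsilon_1\lambda^2$-flat on }B_{r_0}(v)\}.$$
Then $\mathbb P(\mathcal F^c)\le Ce^{-cn}$ for all $v\in B_{\rho n}(nz)$.

*Step 2: descent.* Let $R_0$ be a large constant. For $j\ge1$ with $r_j\ge R_0$, put
$$r_j=\lambda\theta^{j-1}r_0,\qquad \bar r_j=\max(r_j,\sqrt n),\qquad \eta_j=C_0(\bar r_j/r_0)^\nu+r_j^{-1/7}.$$
Tile the lattice by blocks of $\lfloor r_j^{1/2}\rfloor\times\lfloor r_j^{1/2}\rfloor$ points. Let $\mathcal M_j$ be the event that the masses of the blocks in $B_{r_j}(v)$ agree up to a factor $1+\eta_j$.

On $\mathcal F\cap\bigcap_{i<j}\mathcal M_i$ we may iterate Lemma 4.4, starting at radius $r_1$. The relative errors and the total change of the Hessian are at most $C(\epsilon_1+\sum\eta_i)$. Take $\epsilon_1$ and $\lambda$ small, and $R_0$ and $n$ large. Then on this event $E$ is $\epsilon$-flat at all radii in $[r_j,r_0]$.

Let $\mathcal G_j$ be the event that $s\le2N$ and $E$ is $\epsilon$-flat at all radii in $[\bar r_j,r_0]$. Take $C_0$ large compared with the constant in Corollary 3.2. That corollary then allows us to apply Lemma 4.3, with $\delta=\eta_j/10$, to each pair of blocks. We obtain
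$$\mathbb P(\mathcal M_j^c)\le Cr_j^2\bigl(e^{-c\sqrt{r_j}}+3N\,\mathbb P(\mathcal G_j^c)\bigr).$$

There are $O(\log n)$ steps before $r_j$ drops below $\sqrt n$. Induction over these steps gives $\mathbb P(\mathcal G_j^c)\le n^{C\log n}e^{-cn^{1/4}}$. After that $\mathcal G_j$ no longer changes, so the bound holds for all $j$. Summing $\mathbb P(\mathcal M_j^c)$ over $r_j\ge R$ proves the theorem. ∎

## 5. Odd loops and spinors

This section is deterministic. Let $E$ be generic; some edges of the network may have been deleted. Fix a point $o$ inside a face. A *spinor* is a function on the double cover of the network branched at $o$ that changes sign between the sheets.

For $\Omega\subset V$, let $\Delta_\Omega$ and $\Delta^-_\Omega$ be the Dirichlet Laplacians on functions and on spinors. Set
$$\mathcal D(\Omega)=\log\det\Delta^-_\Omega-\log\det\Delta_\Omega.$$
Expanding the logarithms shows that $\mathcal D(\Omega)$ is twice the random walk loop measure of the loops in $\Omega$ that wind an odd number of times around $o$.

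A *terminal* is a set of edges leaving $\Omega$. We use two kinds of pairs of terminals.

1. The set $\Omega$ is a disc, and the terminals are two distinct edges leaving it.
2. The set $\Omega$ is $V\setminus\beta$, where $\beta$ is a simple path ending at a corner. The first terminal consists of the edges into $\beta$. The second consists of the edges into the other two corners.

In both cases the two terminals can be joined to infinity by disjoint trees that avoid the network on $\Omega$. Each terminal thus has two lifts to the cover. Let $h_i$ be the harmonic spinor on $\Omega$ with boundary values $\pm1$ on the lifts of the $i$-th terminal, and zero on all other edges leaving $\Omega$.

**Lemma 5.1** (cf. [La], [BLV]). *Let $u,u'\in\Omega$ lie on the face containing $o$. Consider the spanning forest of $\Omega$ with wired boundary. The probability that the branches from $u$ and $u'$ are disjoint in $\Omega$ and leave it through the two terminals, one through each, is*
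$$e^{\mathcal D(\Omega)}\,\bigl|h_1(u)h_2(u')-h_2(u)h_1(u')\bigr| .$$

*Proof.* By the matrix-tree theorem, a given pair of disjoint branches $\eta,\eta'$ has probability
$$\prod_{e\in\eta\cup\eta'}c_e\cdot\det\Delta_{\Omega\setminus(\eta\cup\eta')}\big/\det\Delta_\Omega.$$
Fomin's identity [Fom] holds for signed weights. It expresses $h_1(u)h_2(u')-h_2(u)h_1(u')$ as the sum of the same terms with $\Delta^-$ in place of $\Delta$. Each term carries the sign of the pairing and the signs of the sheets on which the two branches end.

No cycle in $\Omega\setminus(\eta\cup\eta')$ surrounds $o$. So the two determinants of this set coincide.

It remains to see that all terms have the same sign. Extend the branches to disjoint simple curves from $o$ to infinity. Continue their arguments from fixed initial values $\vartheta<\vartheta'<\vartheta+2\pi$. The final values satisfy the same inequalities. Suppose the terminals reach infinity at arguments $\vartheta_1<\vartheta_2<\vartheta_1+2\pi$. Then, modulo a common multiple of $2\pi$, the final values are $(\vartheta_1,\vartheta_2)$ for one pairing and $(\vartheta_2,\vartheta_1+2\pi)$ for the other. The sheet sign therefore cancels the sign of the pairing. ∎

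In the next two lemmas all discs are centered at the origin. We assume that $E$ is $\epsilon$-flat on $B_r$ for all $r\in[R,L]$, where $R\ge1/\epsilon$. The point $o$ and any deleted edges lie in $B_{R/8}$. Fix $\gamma\in(0,\frac14)$.

**Lemma 5.2.** *If $\epsilon$ is small enough, then for $R\le r\le L/C$*
$$\mathcal D(B_r)\ge(\tfrac14-\gamma)\log\frac rR-C.$$
*If no edges are deleted, then also*
$$\mathcal D(B_r)-\mathcal D(B_R)\le(\tfrac14+\gamma)\log\frac rR+C.$$

*Proof. Step 1: one annulus.* Consider a flat sequence on $B_{2e^T}$, and let $\mathcal A=\{1<|x|<e^T\}$ with $T\ge2$. We show that $\mathcal D(\mathcal A)$ converges to a number of the form $T/4+O(\log T)$.

Let $\vartheta$ be the polar angle. For $\theta\in[0,\frac12]$, let $\Delta^\theta$ be the Dirichlet Laplacian on functions on $\mathcal A$ with monodromy $e^{2\pi i\theta}$. Let $G$ be its Green function, extended by zero outside $\mathcal A$. For nearby vertices, taken on the same sheet, put $I(w,u)=\operatorname{Im}G(w,u)$. This function is antisymmetric. It is harmonic in each variable even on the diagonal, because the source is real. Differentiating the determinant gives
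$$\partial_\theta\log\det\Delta^\theta=2\sum_ec_e\,\nabla_e\vartheta\ \nabla_eI(\cdot,u_e),\tag{5.1}$$
where $u_e$ is an endpoint of $e$.

We first bound $I$. We have $|G|\le G_0$, where $G_0$ is the ordinary Green function of the disc $B_{3e^T/2}$. The function $\varphi=\min(G_0(\cdot,u),\lambda)$ has energy at most $\lambda$. The bound on total variation in §3 gives $\|\hat\varphi\|_{L^1}\le C\sqrt\lambda$. Together with the Harnack inequality, this bounds $G_0$ away from the diagonal. By the maximum principle, $I$ is bounded near the diagonal, uniformly in $\theta$.

Cover $\mathcal A$ by discs $B$ of radius $1/10$. The function $u\mapsto|\nabla_eI(\cdot,u)|$ is subharmonic. So on $B$ it is at most $Ck_e$, where $k_e$ is its average against the harmonic measure of the doubled disc, seen from the center. The energy bound in the proof of Lemma 3.1 gives $\sum_{e\subset B}c_ek_e^2\le C$.

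By (3.1) and the Cauchy–Schwarz inequality, it follows that (5.1) is uniformly bounded. It also follows that the edges within distance $\delta$ of $\partial\mathcal A$ contribute $O(\sqrt\delta)$. In the interior, the bounded harmonic functions $u\mapsto\nabla_eI(\cdot,u)/k_e$ are asymptotically equicontinuous. So on each piece of a fine partition of unity we may replace $u_e$ by one fixed vertex, at a small total cost.

For a fixed pole, $G$ converges to the continuum Green function. Indeed, by Lemma 3.1 any subsequential limit is harmonic off the pole and vanishes on $\partial\mathcal A$. Near the pole, $G$ differs by a bounded harmonic function from the Green function of a small disc. The limit of the latter is positive and has unit flux by (3.2), so it has the correct logarithmic singularity. By (3.2), the sum (5.1) therefore converges to its continuum analog.

To compute this analog, use the coordinate $x=\log|z|\in[0,T]$ and the Fourier modes $e^{i(k+\theta)\vartheta}$. On the infinite cylinder, a source at axial distance $d$ contributes
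$$J(d)=\sum_{k\in\mathbb Z}\operatorname{sgn}(k+\theta)\,e^{-|k+\theta|d}=\frac{\sinh((\frac12-\theta)d)}{\sinh(d/2)} .$$
This function decreases from $J(0)=1-2\theta$, and it is at most $e^{-\theta d}$. The reflections of the source in the two ends give two alternating series. So the limit of (5.1) is
$$(1-2\theta)T+O\Bigl(\int_0^TJ(2x)\,dx\Bigr).$$
Integrating over $\theta\in[0,\frac12]$ gives $T/4+O(\log T)$.

*Step 2: crossing loops.* Let $e^T=4K$. Consider the loops in $B_{4K}$ that visit $B_1$ and leave $B_4$. Their measure is $\sum_k\operatorname{tr}(\mathsf P^k)/k$. Here $\mathsf P$ is the transition kernel on $B_1$ for the walk that leaves $B_4$ and then returns to $B_1$, and is killed outside $B_{4K}$.

By Lemma 3.1, the row sums of $\mathsf P$ tend to $1-\log4/\log4K$. By the Harnack inequality, $\operatorname{tr}\mathsf P^k$ is at most $C$ times a row sum of $\mathsf P^k$. So the measure of these loops is eventually at most $C\log\log K$.

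*Step 3: many annuli.* Choose $K$ large and then $\epsilon$ small. The lower bound follows by applying Step 1 to disjoint annuli.

For the upper bound, put $r_j=K^jR/4$. A loop not contained in $B_R$ lies in $B_{4r_{j+1}}$ but not in $B_{4r_j}$, for some $j\ge0$. Either it stays in $B_{4r_{j+1}}\setminus B_{r_j}$, or it is a crossing loop as in Step 2. So each $j$ contributes at most $\frac14\log K+C\log\log K$. ∎

For a spinor $h$, write $\mathsf m(r)=\max_{B_r}|h|$.

**Lemma 5.3.** *Let $K$ be large, and let $\epsilon$ be small depending on $K$. Suppose $h$ is a harmonic spinor on $B_r$, with $R/\epsilon\le r\le L$. Then*

*(a) $\mathsf m(r/K)\le K^{-1/2+\gamma}\,\mathsf m(r)$;*

*(b) if $\mathsf m(r/K)\ge K^{-1}\mathsf m(r)$, then $\mathsf m(r/K^2)\ge K^{-1/2-\gamma}\,\mathsf m(r/K)$.*

*Proof.* Normalize $\mathsf m(r)=1$ and pass to a limit along a flat sequence. The limit is a bounded odd harmonic function of $\sqrt z$. So it equals $\operatorname{Re}(\xi\sqrt z)+O(|z|^{3/2})$ with $|\xi|\le C$. Since $|h|$ is subharmonic, the quantities $\mathsf m(r/K)$ and $\mathsf m(r/K^2)$ converge as well. This gives (a).

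In case (b) the hypothesis forces $|\xi|\ge\frac12K^{-1/2}$. The first term then dominates at both radii. ∎

## 6. Length of domain walls

**Proposition 6.1.** *Given $q$, a primitive vector $a$, and $\gamma\in(0,\frac14)$, there is $\epsilon>0$ with the following property. Let $E$ be generic and $\epsilon$-flat on $B_r(v)$ for all $r\in[R,\rho n]$, where $R\ge1/\epsilon$. Put $v'=v+a$.*

*(i) We have $\mathbf P(v\not\leftrightarrow v')\le CR^3n^{-3/4+3\gamma}$, with $C$ independent of $R$ and $n$.*

*(ii) If also $A_u\ge\delta$ for all $u\in B_{5R/\epsilon}(v)$, then $\mathbf P(v\not\leftrightarrow v')\ge cn^{-3/4-3\gamma}$ for $n\ge n_0$. Here $c$ and $n_0$ may depend on $R,\delta,\rho$.*

*Proof.* Center all discs at $v$. For small $\epsilon$, the triangles that meet the segment $[v,v']$ lie in $B_{R/10}$.

*Proof of (i).* The points $v$ and $v'$ are joined by a path of at most $CR^2$ sides of these triangles. So it suffices to bound $\mathbf P(u\not\leftrightarrow u')$ for one such side $uu'$. Put $o$ in a triangle containing it.

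Let $r=\rho n/C$. We may assume $r\ge CR$, since otherwise (i) is trivial. Wiring the complement of $B_r$ stochastically decreases the forest inside $B_r$; see [LP, Chs. 4 and 10]. So $\mathbf P(u\not\leftrightarrow u')$ is at most the probability that the two branches in the wired disc are disjoint. By Lemma 5.1 this probability is
$$e^{\mathcal D(B_r)}\sum_{\{e,e'\}}|h_e(u)h_{e'}(u')-h_{e'}(u)h_e(u')|,$$
where the sum is over pairs of edges leaving $B_r$.

Inside $B_R$, expand each $h_e$ in the analogous spinors of $B_R$, and apply the Cauchy–Binet formula. By Lemma 5.1 for $B_R$, the absolute values of the minors of those spinors sum to at most $e^{-\mathcal D(B_R)}$. Therefore
$$\mathbf P(u\not\leftrightarrow u')\le e^{\mathcal D(B_r)-\mathcal D(B_R)}\Bigl(\sum_e\max_{B_{2R}}|h_e|\Bigr)^2 .$$

Now $|h_e|$ is at most the harmonic measure of $e$. So $\sum_e\max_{B_{r/2}}|h_e|\le C$ by the Harnack inequality. Lemmas 5.2 and 5.3(a) bound the right side by $C(r/R)^{1/4+\gamma}(R/r)^{1-2\gamma}$. This proves (i).

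*Proof of (ii). Step 1: putting $v$ and $v'$ on one face.* Let $R_1=R/\epsilon$. The cells of the vertices in $B_{5R_1}$ have bounded diameter and area at least $\delta$. So their widths are bounded below, and the conductances there are bounded above.

Call an edge *light* if $c_e<\delta'$, and *heavy* otherwise. For small $\delta'$, the total length of the sides dual to light edges in this region is less than $R_1$ and less than all these widths. Then some circle of radius between $2R_1$ and $3R_1$ avoids these sides. Moreover, from each cell and in each direction, some ray avoids them up to distance $4R_1$ from the center. Reading off the cells along these curves gives:

- a heavy circuit around $B_{R_1}$;
- for each $u\in B_{R_1}$ and each $\xi\ne0$, a heavy path from $u$ to the circuit along which $\langle\cdot,\xi\rangle$ strictly increases.

Delete the edges that cross the open segment $(v,v')$. Heavy paths with $\xi$ pointing perpendicularly away from the line $vv'$ survive. So in the new network the effective resistance between the ends of each deleted edge is bounded. It follows that the original forest avoids all deleted edges with probability at least $c$. Conditioned on this event, it is the forest of the new network.

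It is thus enough to prove (ii) for the new network, which we use from now on. In it $v$ and $v'$ lie on one face. Put $o$ in this face, next to the segment.

We also record that
$$\mathbf P(u\text{ is in the tree of }p_1)=b_1(u)+O(1/n).\tag{6.1}$$
Indeed, the left side is harmonic and has the same corner values as $b_1$. In the new network, $\Delta b_1$ is a sum of boundedly many dipoles of strength $O(1/n)$, placed across bounded resistances.

*Step 2: exposing one branch.* Let $\pi(r)=\max_{w\in B_r}\mathbf P(v\not\leftrightarrow w)$. By (6.1), $\pi(r)\ge cr/n$ when $r$ is of order $n$. Also $\pi\le1$. So among the first boundedly many radii $r=8^{-j}\rho n$, $j\ge1$, there is one with $\pi(8r)\le9\pi(r)$. Fix this $r$ and a maximizing vertex $w$.

Let $\beta$ be the branch from $w$ to its corner, and put $\phi(u)=\mathbf P(u\not\leftrightarrow w\mid\beta)$. By Wilson's algorithm, $\phi$ is the harmonic measure of the other two corners in $V\setminus\beta$. In particular it is subharmonic on $V$.

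Average over $\beta$. The mean of $\phi(v)$ is $\pi(r)$. For $u\in B_{8r}$, the mean of $\phi(u)$ is at most $2\pi(8r)\le18\pi(r)$. By subharmonicity and the Harnack inequality, the mean of $\max_{B_{3r}}\phi$ is at most $C\pi(r)$.

Call $\beta$ *good* if $0<\max_{B_{3r}}\phi\le2C\phi(v)$. This constant does not depend on $\epsilon,\rho,R,\delta$. Good branches account for at least half of the mean of $\phi(v)$, and $\pi(r)\ge c$. So it suffices to prove that for good $\beta$
$$\mathbf P(v\not\leftrightarrow v'\mid\beta)\ge c\,\phi(v)\,n^{-3/4-3\gamma}.\tag{6.2}$$

Let $d\le r$ be the distance from $v$ to $\beta$. By Lemma 3.1(c), $d\ge cr$. Let $h_1,h_2$ be the spinors of Lemma 5.1 for $\Omega=V\setminus\beta$. Then $|h_1|\le1$ and $|h_2|\le\phi$. By Lemma 5.2, $e^{\mathcal D(\Omega)}\ge cn^{1/4-\gamma}$. We will show that
$$\max(|h(v)|,|h(v')|)\ge cn^{-1/2-\gamma}\quad\text{for all }h=s_1h_1+s_2\frac{h_2}{\phi(v)}\text{ with }s_1^2+s_2^2=1.\tag{6.3}$$
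This bounds both singular values of the map $(s_1,s_2)\mapsto(h(v),h(v'))$ from below. Lemma 5.1 then gives (6.2).

We will use one topological fact. The four lifted terminals carry values of the form $x,y,-x,-y$ in cyclic order. Join those with positive values outside the cover of $P$, and do the same for those with negative values. The graph stays planar. By the maximum principle,

$(*)$ *for every $\lambda>0$, each of the sets $\{h\ge\lambda\}$ and $\{h\le-\lambda\}$ is connected.*

*Step 3: the leading coefficient.* Consider any sequence of these configurations with $\epsilon\to0$ and $r/R\to\infty$. Rescale so that $d=1$, and pass to a subsequence. Then $h$ and $\phi/\phi(v)$ converge in the unit disc, the coefficients $s_i$ converge, and the point of $\beta$ nearest to $v$ tends to a point $z_0$ of the unit circle.

We first show that the limit of $h$ is not identically zero. There are two cases.

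Suppose $\lim s_1\ne0$. By the maximum principle, there is a path from $v$ to the second terminal on which $\phi\ge\phi(v)$. By Lemma 3.1(c) this path stays away from $z_0$. Cut the plane along it. Then $h_1$ has a single-valued branch that equals 1 on all of $\beta$. By Lemma 3.1(c), the limit of $|h|$ tends to $|\lim s_1|$ at $z_0$.

Suppose $\lim s_1=0$ and $h\to0$. Cut the plane along the radius from $o$ to $\beta$, and then along $\beta$ to infinity. Choose the branch of $h_2$ that equals 1 on the second terminal. Then $\phi-h_2$ is harmonic off the cut and vanishes on the boundary. So its maximum is attained at a vertex adjacent to the radial cut. On these vertices $h_2/\phi(v)\to0$ uniformly; near $z_0$ this follows from $|h_2|\le\phi$. Hence the limit of $\phi/\phi(v)$ is bounded on the disc by its maximum on the radius. This limit is harmonic, equals 1 at the center, and tends to 0 at $z_0$. That contradicts the strong maximum principle.

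So the limit of $h$ has a leading term $\operatorname{Re}(\xi z^{k/2})$ with $\xi\neq0$ and $k$ odd. Suppose $k\ge3$. On the cover there are then four short rays from $o$ on which the limit has alternating signs. Choose $\lambda$ smaller than $|h|$ at their outer ends, and a small disc about $o$ on which $|h|<\lambda$. By $(*)$, the two positive rays are connected outside this disc through positive values. The two negative rays are connected in the same way through negative values. This contradicts planarity, so $k=1$.

By a diagonal argument, $|\xi|$ is bounded below uniformly over all such limits. So for $K$ large and then $\epsilon$ small, we have $\mathsf m(d/2K)\ge cK^{-1/2}\ge K^{-1}\mathsf m(d/2)$. Iterating Lemma 5.3(b) gives
$$\mathsf m(R_1)\ge cn^{-1/2-\gamma}.$$

*Step 4: the last few edges.* Let $\Xi$ be a large constant. The disc $B_{5R_1}$ has boundedly many vertices. So there is $\lambda$ between $c\,\mathsf m(R_1)$ and $\mathsf m(R_1)/\Xi$ such that no vertex of this disc has $\lambda\le|h|<\Xi\lambda$. Suppose that $|h(v)|<\lambda$ and $|h(v')|<\lambda$.

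By the maximum principle, the heavy circuit contains a vertex $u^*$ with $|h(u^*)|\ge\mathsf m(R_1)$. Follow heavy paths from $v$ and $v'$, on opposite sides of the line $vv'$, until they reach the circuit. Continue along the circuit to $u^*$ from opposite sides. Stop each path just before its first vertex with $|h|\ge\lambda$. The two stopped paths are disjoint.

At the last vertex of each path, a heavy edge leads to a vertex with $|h|\ge\Xi\lambda$. If $\Xi$ is large, harmonicity forces another neighbor where $|h|\ge\lambda$ and $h$ has the opposite sign.

The lifts of the two paths are therefore four disjoint connected sets. Each of them touches the face containing $o$, the set $\{h\ge\lambda\}$, and the set $\{h\le-\lambda\}$. By $(*)$, this gives a $K_{3,3}$ minor in a planar graph, which is impossible.

Hence $\max(|h(v)|,|h(v')|)\ge\lambda$. This is (6.3). ∎

*Proof of Theorem A.* Choose $\gamma<\frac14$ so that $4\gamma$ is less than the $\epsilon$ of the theorem. Suppose that along some sequence of $n$ a positive fraction of the slopes violate the bounds. Pass to the subsequence of Theorem 4.1.

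Fix a point $z$ to which that theorem applies, together with its form $q$. Take the flatness parameter from Proposition 6.1, and then take $\rho$ from Theorem 4.1. Let $v\in B_{\rho n}(nz)$.

By Theorem 4.1, the smallest admissible $R$ in Proposition 6.1 has a stretched exponential tail. The probability that there is no admissible $R$ decays faster than any power of $n$. Part (i) of the proposition and Theorem C give
$$\mathbb E|M_v\triangle M_{v+a}|\le Cn^{5/4+3\gamma}.$$

Next fix $R$ so that the flatness hypothesis holds with probability at least $3/4$. Let $\kappa>0$. By Lemma 4.2, the expected fraction of slopes with $A_u<\delta$ is as small as we wish when $\delta$ is small and $n$ is large. So there is $\delta>0$ such that, for all but $\kappa N$ slopes $v$, the extra hypothesis of (ii) holds with probability at least $1/2$. For these $v$,
$$\mathbb E|M_v\triangle M_{v+a}|\ge cn^{5/4-3\gamma}.$$

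Since $\kappa$ is arbitrary, only $o(N)$ slopes in $B_{\rho n}(nz)$ violate the bounds of the theorem. Finitely many such discs cover all but an arbitrarily small fraction of $P$. This is a contradiction. ∎
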